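\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\B}{\mathcal B}
\newcommand{\bs}{\backslash}

\begin{document}
\title[Projectivity of the Steinberg representation]{Projectivity Theorem for the Steinberg Representation and Closed Subgroups of $p$-adic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an isotropic almost simple group over a non-Archimedean local field, and let $H$ be a closed subgroup whose compact open subgroups have bounded volume. We prove that the Steinberg representation of $G$ is a projective $H$-module if and only if $H\bs G$ is not compact. The subgroup need not be algebraic, and the coefficients need not be a field. For instance, the integral Steinberg module is projective over the group ring of every torsion-free discrete subgroup which is not cocompact.

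The proof moves subcomplexes of the building away from an $H$-invariant set along random Weyl sectors. We give applications to generalized Whittaker models and to the cohomology of lattices.
\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a non-Archimedean local field. Following D.~Prasad \cite{Pr18}, the restriction of a representation $\pi$ of a reductive $F$-group to a subgroup $H$ is studied through all the groups $\Ext^i_H(\pi,V)$, and a basic problem is to show that the higher ones vanish. For $(\GL_{n+1},\GL_n)$, this was done for generic representations by Chan--Savin \cite{CS21} and for standard modules by Chan \cite{Ch21b}. R.~Chen \cite{Che23} did it for tempered representations of orthogonal and unitary groups.

The strongest form of Ext-vanishing is that $\pi|_H$ is projective. The Steinberg representation has this property for each of those pairs \cite{CS21,Che23} (see also \cite{CS20} for Bessel models and \cite{Br18} for symmetric pairs of rank one). The proofs use Bernstein--Zelevinsky derivatives, Hecke algebras and orbits on flag varieties, all of which are tied to the particular subgroup. The aim of this paper is to show that the projectivity has almost nothing to do with the subgroup.

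Let $G$ be the group of $F$-points of a connected semisimple group of $F$-rank $d\geq 1$, and let $P_0$ be a minimal parabolic subgroup. For a commutative ring $R\neq0$, set
\[ \St_R=C^\infty(G/P_0,R)\Big/\sum_{P\supsetneq P_0}C^\infty(G/P,R). \]
We say that $R$ is \emph{good} for a closed subgroup $H$ if $[K_1:K_2]$ is invertible in $R$ for all compact open subgroups $K_2\subset K_1$ of $H$. Thus $\mathbb C$ is always good, and every ring is good for a torsion-free discrete subgroup. Projectivity and $\Ext$ refer to the category of smooth $R[H]$-modules. Our main result is:

\begin{theorem}\label{thm main}
Suppose $G$ is almost simple. Let $H\subset G$ be a closed subgroup whose compact open subgroups have bounded Haar measure, and let $R$ be good for $H$. Then $\St_R|_H$ is projective if and only if $H\bs G$ is not compact.
\end{theorem}

There is no condition on the characteristic of $F$ or on its residue field. The hypothesis on $H$ holds for reductive subgroups, for torsion-free discrete subgroups, and for all discrete subgroups if $\mathrm{char}\,F=0$.

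We deduce Theorem \ref{thm main} from a statement which allows products and unipotent radicals. Assume that all almost simple factors of $G$ are isotropic, and let $\widetilde G=\prod_j\widetilde G_j$ be the $F$-points of the simply connected cover, written as a product of almost simple groups. A unimodular closed subgroup $H$ has a \emph{spectral gap} if no $\widetilde G_j$ has almost invariant vectors in $L^2(H\bs G)$. For a cell $\sigma$ of the Bruhat--Tits building of $G$, let $H_\sigma$ be its pointwise stabilizer in $H$. A smooth $H$-module $V$ has \emph{bounded isotropy} if $\vol(H_\sigma)$ is bounded as $\sigma$ runs through the cells with $V^{H_\sigma}\neq0$.

\begin{theorem}\label{thm general}
Let $H\subset G$ be a unimodular closed subgroup with a spectral gap, and let $R$ be good for $H$. If $V$ is a smooth $R[H]$-module with bounded isotropy, then for all $i\geq1$,
\[ \Ext^i_H(\St_R,V)=0 . \]
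\end{theorem}

For algebraic subgroups, we obtain the following (see Section \ref{ss whittaker} for the notation in (2)). It includes the Bessel, Shalika and Ginzburg--Rallis models.

\begin{corollary}\label{cor algebraic}
Suppose $G$ is almost simple.
\begin{enumerate}
\item Let $H$ be the $F$-points of a proper connected reductive subgroup, and let $R$ be good for $H$. Then $\St_R|_H$ is projective.
\item Suppose $\mathrm{char}\,F=0$ and $d\geq2$. Let $(U,\psi)$ be attached to an even $\mathfrak{sl}_2$-triple, and let $H_0$ be a connected reductive subgroup centralizing the triple. Then the twisted Jacquet module $(\St_{\mathbb C})_{U,\psi}$ is a projective $H_0$-module.
\end{enumerate}
\end{corollary}

For discrete subgroups, Theorem \ref{thm main} is a statement on dualizing modules. The theorem of Garland and Casselman \cite{Ga73,Ca74} gives the vanishing of the cohomology of a cocompact lattice in degrees $0<j<d$ with complex coefficients. It has been extended to general unitary and to $L^p$ coefficients \cite{BaS23,BBBS26}. We get a version in which the coefficients carry no norm and may have torsion.

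\begin{corollary}\label{cor lattice}
Suppose $G$ is almost simple. Let $\Gamma\subset G$ be a torsion-free cocompact lattice and let $\Lambda\subset\Gamma$ be any subgroup of infinite index. Then the dualizing module of $\Gamma$ is a projective $\mathbb Z[\Lambda]$-module, and for every $\mathbb Z[\Lambda]$-module $N$,
\[ H^j(\Gamma,\mathbb Z[\Gamma]\otimes_{\mathbb Z[\Lambda]}N)=0\qquad (j\neq d). \]
\end{corollary}

Theorem \ref{thm main} fails without the hypothesis on compact subgroups (Example \ref{ex horospherical}). It is also special to the Steinberg representation. By Chan's classification \cite{Ch21a}, for $n\geq2$ the twists of $\St$ are the only irreducible Iwahori-spherical representations of $\GL_{n+1}(F)$ that are projective over $\GL_n(F)$. We do not obtain an analogue, for non-algebraic subgroups, of the Ext-vanishing for all standard modules in \cite{Ch21b}.

We now describe the proof. By Borel--Serre \cite{BS76}, $\St_R$ is resolved by the compactly supported cochains on the building. The problem is then to fill an $H$-invariant cycle of degree less than $d$ by a \emph{locally finite} chain. Averaging methods lead to infinite sums, which make no sense for a general $V$. We use the spectral gap only to show that a random Weyl sector, starting far from a given $H$-invariant set, is likely to miss that set altogether. The spherical building at infinity is $(d-2)$-connected, so the directions chosen at different cells can be joined up in dimensions less than $d$. The Lov\'asz local lemma lets us make all the choices simultaneously.

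Several ingredients have precedents. Coning to a random chamber of a spherical building is due to Gromov \cite{Gr10}. Measure-theoretic forms of the Tits building are used to prove vanishing below the rank in \cite{Mo10} and \cite{BBBS26}. The idea of measuring a cochain by its support comes from \cite{KKL14,EK15}, where finite quotients of buildings with large residue field are treated by a local argument. That argument is not used here.

\section{Preliminaries}

\subsection{Notations}\label{ss notations}

We refer to \cite{Ti79,AB08,BH99} for the facts in this subsection. The building $\B$ of $G$ is a locally finite polysimplicial $\mathrm{CAT}(0)$ complex of dimension $d$, on which $G$ acts properly and cocompactly. Cells are relatively open, and $\tau\leq\sigma$ means $\tau\subset\overline\sigma$. For a set $S$ of cells, $|S|$ is their union. The group $\widetilde G$ acts on everything through its map to $G$, and it is transitive on alcoves.

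Let $\Delta$ be the spherical building at infinity, with its angular metric $\angle$. It has dimension $d-1$. Let $W$ be its Weyl group and let $\Omega=G/P_0$ be its set of chambers. For $x\in\B$ and $p\in\Delta$, let $t\mapsto\gamma(x,p,t)$ be the unit speed ray from $x$ to $p$. For opposite chambers $\eta,\zeta$ and $w\in W$, let $[\eta,\zeta]_w$ be the chamber at Weyl distance $w$ from $\eta$ in the apartment containing $\eta$ and $\zeta$. This operation is continuous and $G$-equivariant.

Fix an apartment of $\B$. In it, fix a special vertex $o$, an alcove $C_0$ with vertex $o$, and a closed sector $\mathcal C$ with vertex $o$. Let $\xi_0\in\Omega$ be the direction of $\mathcal C$. Set $Y=G\cdot o$. For $y\in Y$, the stabilizer $K_y$ of $y$ is transitive on $\Omega$. Let $\nu_y$ be the unique $K_y$-invariant probability measure on $\Omega$. Set $K=K_o$ and normalize $\vol(K)=1$. We shall use:
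\begin{enumerate}
\item[(B1)] $\dist(\gamma(x,p,t),\gamma(x',p',t))\leq\dist(x,x')+t\angle(p,p')$.
\item[(B2)] Let $b$ be an interior point of a chamber of $\Delta$. Each point $p$ of the $(d-2)$-skeleton of $\Delta$ has $\angle(b,p)<\pi$. The geodesic from $p$ to $b$ is unique, depends continuously on $p$, and lies in each apartment containing $b$ and $p$.
\item[(B3)] The chambers opposite to a given chamber have full $\nu_y$-measure. For each $r$ there is a constant $c(r)$ with $\nu_{y'}\leq c(r)\nu_y$ whenever $\dist(y,y')\leq r$.
\end{enumerate}
We fix $r_0$ and, for each cell $\sigma$, a point $y_\sigma\in Y$ such that $\overline\sigma$ lies in the closed ball of radius $r_0$ about $y_\sigma$. No equivariance of $\sigma\mapsto y_\sigma$ is needed.

\subsection{A resolution of the Steinberg representation}

Let $C_c^j$ be the module of finitely supported oriented cellular $j$-cochains on $\B$ with values in $R$. By Borel--Serre \cite[Section 5]{BS76}, there is an exact sequence of $G$-modules
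\begin{equation}\label{eqn resolution}
0\to C_c^0\to C_c^1\to\dots\to C_c^d\to\St_R\to0 .
\end{equation}
(The group $\St_{\mathbb Z}$ is free abelian, so the case of $R$ follows from that of $\mathbb Z$.)

Let $H$ be a closed subgroup for which $R$ is good. The $R$-module spanned by an $H$-invariant set of oriented $j$-cells is a direct sum of modules compactly induced from sign characters of compact open subgroups of $H$. It is therefore projective. In particular, \eqref{eqn resolution} is a projective resolution over $H$.

For a smooth $R[H]$-module $V$, set $\mathcal K_j(V)=\Hom_H(C_c^j,V)$. An element is a $V$-valued function $z$ on oriented $j$-cells, with no condition on its support, such that
\[ z(-\sigma)=-z(\sigma),\qquad z(h\sigma)=h\cdot z(\sigma)\quad(h\in H). \]
We view $z$ as the infinite chain $\sum z(\sigma)\sigma$. The differential is the usual boundary $\partial$, which is defined since $\B$ is locally finite. Thus:

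\begin{lemma}\label{lem ext}
For all $i\geq0$, $\Ext^i_H(\St_R,V)\cong H_{d-i}(\mathcal K_\bullet(V))$.
\end{lemma}

\subsection{Invariant sets of finite volume}

Suppose $H$ is unimodular, and fix a Haar measure on it. For an $H$-invariant set $S$ of cells, define
\[ \vol(S)=\sum_{\sigma\in H\bs S}\vol(H_\sigma)^{-1}. \]
The number of cells meeting a ball of radius $r$ is bounded in terms of $r$. So if $\sigma$ and $\tau$ are at distance at most $r$, the indices of $H_\sigma\cap H_\tau$ in $H_\sigma$ and in $H_\tau$ are bounded in terms of $r$. It follows that the cells within a fixed distance of a set of finite volume again form a set of finite volume.

The subset $H\bs HgK$ of $H\bs G$ has measure $\vol(H_{go})^{-1}$. Hence we may identify
\[ L^2(H\bs G)^K=\ell^2(H\bs Y), \]
where the orbit of $y$ has mass $\vol(H_y)^{-1}$.

Let $\mathcal S$ be the collection of $H$-invariant sets $S$ of cells which have finite volume and are \emph{open}, meaning that $\tau\in S$ and $\tau\leq\sigma$ imply $\sigma\in S$. For $S\in\mathcal S$, the complement $\B_S=\B\setminus|S|$ is a subcomplex. There is an increasing sequence in $\mathcal S$ containing every cell in one of its terms.

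\section{Random sectors}\label{s random}

Throughout this section, $H$ is unimodular and has a spectral gap. Let $\rho$ be the representation on $L^2(H\bs G)$ by right translation.

\subsection{A lemma}

Let $I\subset\widetilde G$ be the Iwahori subgroup fixing $C_0$, and let $e_I$ be the orthogonal projection onto the $I$-fixed vectors. The cone $\mathcal C$ has $d$ extreme rays. For the $i$-th ray, choose an element $a_i$ of the maximal split torus of the corresponding factor $\widetilde G_j$ which translates the apartment along that ray. We take $a_i$ so large that $C_0$ and $a_iC_0$ have disjoint closures. For $n\in\mathbb Z_{\geq0}^d$, set $a^n=\prod a_i^{n_i}$ and $|n|=\sum n_i$. There is a constant $r_1$ such that each point of $\mathcal C$ is within distance $r_1$ of some $a^no$.

\begin{lemma}\label{lem decay}
There is $\theta<1$ such that $\|e_I\rho(a^n)e_I\|\leq\theta^{|n|}$ for all $n$.
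\end{lemma}

\begin{proof}
Let $MU_0$ be the minimal parabolic subgroup of $\widetilde G$ fixing $\xi_0$, where $M$ centralizes the split torus. Let $a=a^n$ and $b=a^{n'}$. By the Iwahori factorization, any $k\in I$ is a product $k^-k^+$ with $k^-\in I\cap MU_0^-$ and $k^+\in I\cap U_0$. Both $ak^-a^{-1}$ and $b^{-1}k^+b$ lie in $I$, so $akb\in IabI$. Integrating over $k$ gives
\[ e_I\rho(a)e_I\rho(b)e_I=e_I\rho(ab)e_I . \]
It thus suffices to show that $\|e_I\rho(a_i)e_I\|<1$ for each $i$.

Set $I'=a_iIa_i^{-1}$, and suppose the norm is $1$. Then there are $I'$-fixed unit vectors $v_m$ with $\|e_Iv_m-v_m\|\to0$. They are almost invariant under $I\cup I'$, uniformly. Each compact subset of the open subgroup $\langle I,I'\rangle$ lies in some power of $I\cup I'$. So the $v_m$ are almost invariant for $\langle I,I'\rangle$.

Let $\widetilde G_j$ be the factor containing $a_i$. A subgroup of $\widetilde G_j$ containing an Iwahori subgroup is either parahoric or all of $\widetilde G_j$. The group $\langle I,I'\rangle\cap\widetilde G_j$ contains the Iwahori subgroups of two alcoves with disjoint closures, so it is not parahoric. Hence $\widetilde G_j$ has almost invariant vectors, contrary to the spectral gap.
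\end{proof}

\subsection{Sectors meeting an invariant set}

Let $y=go\in Y$ and $\xi=gk\xi_0\in\Omega$, with $k\in K$. The sector from $y$ in the direction $\xi$ is $gk\mathcal C$. The point $y_n(\xi)=gka^no$ of this sector depends only on $y$, $\xi$ and $n$. For $S\in\mathcal S$, define open subsets of $\Omega$ by
\[ E_{S,n}(y)=\{\xi:\dist(y_n(\xi),|S|)\leq r_0+r_1\},\qquad E_S(y)=\bigcup_nE_{S,n}(y), \]
and set
\[ u_S(y)=\sum_n\nu_y(E_{S,n}(y)). \]
These sets are empty if $S=\emptyset$. The function $u_S$ is $H$-invariant and increases with $S$.

\begin{lemma}\label{lem square integrable}
For $S\in\mathcal S$, we have $u_S\in\ell^2(H\bs Y)$.
\end{lemma}

\begin{proof}
Let $f$ be the characteristic function of $\{y\in Y:\dist(y,|S|)\leq r_0+r_1\}$. As $S$ has finite volume, $f\in L^2(H\bs G)^K$. Let $e_K$ be the projection onto the $K$-fixed vectors. Then
\[ \nu_{go}(E_{S,n}(go))=\int_Kf(gka^n)\,dk=(e_K\rho(a^n)f)(g). \]
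Since $I$ maps into $K$, the function on the right equals $e_Ke_I\rho(a^n)e_If$. By Lemma \ref{lem decay}, its norm is at most $\theta^{|n|}\|f\|$. These bounds are summable in $n$.
\end{proof}

For a cell $\sigma$ and a chamber $\xi\in\Omega$, set
\[ Q(\sigma,\xi)=\{\gamma(x,p,t):x\in\overline\sigma,\ p\in\overline\xi,\ t\geq0\}. \]

\begin{lemma}\label{lem sector}
Let $S\in\mathcal S$ and let $\sigma$ be a cell.
\begin{enumerate}
\item If $\xi\notin E_S(y_\sigma)$, then $Q(\sigma,\xi)\subset\B_S$.
\item For $\nu_{y_\sigma}$-almost every $\xi$, the set $Q(\sigma,\xi)\cap|S|$ is bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $y=y_\sigma$. By (B1), each point of $Q(\sigma,\xi)$ is within distance $r_0$ of the sector from $y$ in the direction $\xi$. It is therefore within distance $r_0+r_1$ of some $y_n(\xi)$. If the point lies in $|S|$, then $\xi\in E_{S,n}(y)$. This proves (1).

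By Lemma \ref{lem square integrable}, $u_S(y)<\infty$. By the Borel--Cantelli lemma, almost every $\xi$ lies in only finitely many of the sets $E_{S,n}(y)$. This proves (2).
\end{proof}

\subsection{Pushing a subcomplex to infinity}

Let $\varepsilon>0$ be a constant, to be fixed below in terms of $G$ only. For $S\in\mathcal S$, define
\[ S^+=S\cup\{\sigma:\dist(\overline\sigma,y)\leq r_0\text{ for some }y\in Y\text{ with }u_S(y)\geq\varepsilon\}. \]
This set is $H$-invariant and open. It has finite volume by Lemma \ref{lem square integrable}, so $S^+\in\mathcal S$. We have
\begin{equation}\label{eqn plus}
\emptyset^+=\emptyset,\qquad S\subset S^+,\qquad S\subset T\ \Rightarrow\ S^+\subset T^+ .
\end{equation}
Moreover, $\nu_{y_\sigma}(E_S(y_\sigma))<\varepsilon$ for every $\sigma\notin S^+$.

\begin{proposition}\label{prop push}
Let $S\subset T$ be in $\mathcal S$, and let $Z\subset\B_{S^+}$ be a finite subcomplex of dimension at most $d-1$. Then the inclusion of pairs
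\[ (Z,Z\cap\B_{T^+})\to(\B_S,\B_T) \]
is homotopic, as a map of pairs, to a map with image in $\B_T$.
\end{proposition}

\begin{proof}
\emph{Step 1: random chambers.} For the cells $\sigma$ of $Z$, choose independent random chambers $\eta_\sigma\in\Omega$ with laws $\nu_{y_\sigma}$. By induction on dimension, define finite sets of chambers
\[ \Omega_\sigma=\{\eta_\sigma\}\cup\{[\eta_\sigma,\zeta]_w:\tau<\sigma,\ \zeta\in\Omega_\tau,\ w\in W\}. \]
The sets $\Omega_\tau$ with $\tau<\sigma$ are independent of $\eta_\sigma$. So by (B3), $\eta_\sigma$ is almost surely opposite to all their members, and $\Omega_\sigma$ is defined. Note that $\Omega_\tau\subset\Omega_\sigma$ for $\tau<\sigma$.

Each member of $\Omega_\sigma$ is given by an expression
\begin{equation}\label{eqn word}
[\eta_{\sigma_k},[\,\cdots[\eta_{\sigma_1},\eta_{\sigma_0}]_{w_1}\cdots]\,]_{w_k},\qquad\sigma_0<\dots<\sigma_k=\sigma,\quad k\geq0,
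\end{equation}
and the number of such expressions is bounded in terms of $G$. Suppose for a moment that all $\eta_\tau$ with $\tau\leq\sigma$ had the same law $\nu_{y_\sigma}$. By equivariance, the law of \eqref{eqn word} would be $K_{y_\sigma}$-invariant, and so equal to $\nu_{y_\sigma}$. Now $\dist(y_\tau,y_\sigma)\leq2r_0$ for $\tau\leq\sigma$. By (B3), the actual joint law of these $\eta_\tau$ is at most a fixed multiple of the one just considered. Hence there is a constant $c$, depending only on $G$, such that for every Borel set $E\subset\Omega$,
\begin{equation}\label{eqn probability}
\mathrm{Prob}(\Omega_\sigma\cap E\neq\emptyset)\leq c\,\nu_{y_\sigma}(E).
\end{equation}

\emph{Step 2: a good outcome.} For a cell $\sigma$ of $Z$, set $S(\sigma)=S$ if $\sigma\in T^+$, and $S(\sigma)=T$ otherwise. In both cases $\sigma\notin S(\sigma)^+$. Let $A_\sigma$ be the event that $\Omega_\sigma$ meets $E_{S(\sigma)}(y_\sigma)$. By \eqref{eqn probability}, it has probability at most $c\varepsilon$.

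The event $A_\sigma$ depends only on the $\eta_\tau$ with $\tau\leq\sigma$. So it is independent of the family of all $A_{\sigma'}$ with $\overline\sigma\cap\overline{\sigma'}=\emptyset$. This family omits at most $D$ other events, where $D$ depends only on $G$. We now fix
\[ \varepsilon=\frac1{3c(D+1)} . \]
The Lov\'asz local lemma \cite[Corollary 5.1.2]{AS16} concerns finitely many events of probability at most $p$, each independent of the family of all but at most $D$ of the others. It says that none of them occurs with positive probability, provided $p(D+1)\exp(1)\leq1$. So with positive probability no $A_\sigma$ occurs.

By \eqref{eqn probability}, each $\Omega_\sigma$ almost surely avoids the null set of Lemma \ref{lem sector}(2) for $T$. With Lemma \ref{lem sector}(1), we obtain an outcome such that for all cells $\sigma$ of $Z$ and all $\xi\in\Omega_\sigma$:
\begin{enumerate}
\item[(a)] $Q(\sigma,\xi)\subset\B_S$;
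\item[(b)] $Q(\sigma,\xi)\subset\B_T$ if $\sigma\notin T^+$;
\item[(c)] $Q(\sigma,\xi)\cap|T|$ is bounded.
\end{enumerate}
We fix this outcome.

\emph{Step 3: a field of directions.} Let $\Delta_\sigma\subset\Delta$ be the union of the closed chambers in $\Omega_\sigma$. We construct a continuous map $p:Z\to\Delta$ with $p(\overline\sigma)\subset\Delta_\sigma$ for all $\sigma$, by induction on the skeleta of $Z$. For a vertex $\sigma$, take any point of $\eta_\sigma$.

Let $\dim\sigma=k$ with $1\leq k\leq d-1$. The map $p$ is already defined on the $(k-1)$-sphere bounding $\sigma$, with values in the finite complex $\Delta'=\bigcup_{\tau<\sigma}\Delta_\tau$. Since $k-1\leq d-2$, this map is homotopic inside $\Delta'$ to a map into the $(d-2)$-skeleton. Then contract along geodesics to an interior point of $\eta_\sigma$. By (B2), this contraction is continuous and takes place in the apartments spanned by $\eta_\sigma$ and the chambers of $\Delta'$. All those apartments lie in $\Delta_\sigma$. So the map on the sphere is null-homotopic in $\Delta_\sigma$, and $p$ extends over $\sigma$.

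\emph{Step 4: the homotopy.} For $x\in Z$ and $0\leq t\leq L$, set $\Phi_t(x)=\gamma(x,p(x),t)$. This is continuous by (B1), and $\Phi_0$ is the inclusion. If $x\in\sigma$, then $\Phi_t(x)\in Q(\sigma,\xi)$ for some $\xi\in\Omega_\sigma$. By (a) and (b), each $\Phi_t$ maps $Z$ to $\B_S$ and $Z\cap\B_{T^+}$ to $\B_T$. There are finitely many pairs $(\sigma,\xi)$, and $\dist(x,\Phi_L(x))=L$. So (c) gives $\Phi_L(Z)\subset\B_T$ for large $L$.
\end{proof}

\begin{corollary}\label{cor zero map}
For $S\subset T$ in $\mathcal S$ and $j\leq d-1$, the natural map
\begin{equation}\label{eqn zero map}
H_j(\B_{S^+},\B_{T^+};R)\to H_j(\B_S,\B_T;R)
\end{equation}
is zero.
\end{corollary}

\begin{proof}
A class on the left is represented by a finite cellular chain. It thus comes from $H_j(Z,Z\cap\B_{T^+};R)$ for a finite subcomplex $Z\subset\B_{S^+}$ of dimension at most $j$. Apply Proposition \ref{prop push}.
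\end{proof}

\section{Proofs of Theorems \ref{thm main} and \ref{thm general}}

The homotopies above are not equivariant. We restore equivariance by projectivity. In Sections \ref{ss equivariant} and \ref{ss proof general} we use only that $H$ is unimodular, that $R$ is good, and that $S\mapsto S^+$ is an operation on $\mathcal S$ which satisfies \eqref{eqn plus} and for which \eqref{eqn zero map} vanishes for $j\leq d-1$.

\subsection{Equivariant homotopies}\label{ss equivariant}

For $S\subset T$ in $\mathcal S$, let $C_\bullet(S,T)$ be the cellular chain complex of the pair $(\B_S,\B_T)$ over $R$. It is spanned by the oriented cells in $T\setminus S$, and its terms are projective $H$-modules. Write $S^{(i)}$ for the result of applying $+$ to $S$ $i$ times, and set $S^*=S^{(d)}$.

\begin{lemma}\label{lem homotopy}
Let $\iota:C_\bullet(S^*,T^*)\to C_\bullet(S,T)$ be the natural map. There are $H$-maps $h_j:C_j(S^*,T^*)\to C_{j+1}(S,T)$, for $j\leq d-1$, such that $\iota=\partial h_j+h_{j-1}\partial$ in each degree $j\leq d-1$.
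\end{lemma}

\begin{proof}
Write $C^{(i)}=C_\bullet(S^{(i)},T^{(i)})$, and denote all the natural maps between these complexes by $\iota$. We show by induction on $k\leq d$ that there are $H$-maps $h_j:C^{(d)}_j\to C^{(d-k)}_{j+1}$, for $j<k$, satisfying the identity in degrees $j<k$. For $k=0$ there is nothing to prove.

Given such maps with $k\leq d-1$, consider
\[ \phi=\iota-h_{k-1}\partial:C_k^{(d)}\to C_k^{(d-k)}. \]
The identity in degree $k-1$ gives $\partial\phi=0$. By the vanishing of \eqref{eqn zero map}, the composite of $\phi$ with $\iota:C^{(d-k)}\to C^{(d-k-1)}$ takes values in boundaries. As $C_k^{(d)}$ is projective, this composite equals $\partial h_k$ for an $H$-map $h_k$. Replacing the earlier $h_j$ by $\iota h_j$ completes the induction.
\end{proof}

\subsection{Proof of Theorem \ref{thm general}}\label{ss proof general}

Let $V$ have bounded isotropy. By Lemma \ref{lem ext}, we must show that each cycle in $\mathcal K_j(V)$ with $j\leq d-1$ is a boundary. For $z\in\mathcal K_j(V)$, let $z|_T$ be the chain which agrees with $z$ on $T$ and is zero elsewhere.

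\medskip\noindent
\emph{Claim.} Let $S\subset T$ be in $\mathcal S$, and let $z\in\mathcal K_j(V)$, $j\leq d-1$, be a cycle vanishing on $S^*$. Then there is $w\in\mathcal K_{j+1}(V)$ vanishing on $S$ such that $z-\partial w$ vanishes on $T$.
\medskip

We have $z(\sigma)\in V^{H_\sigma}$. By bounded isotropy, $\vol(H_\sigma)^{-1}$ is bounded below on the support of $z$. Since $T^*$ has finite volume, $z'=z|_{T^*}$ is supported on finitely many $H$-orbits of cells, all in $T^*\setminus S^*$.

Let $\phi$ be any $H$-map between terms of the complexes $C_\bullet(S^*,T^*)$ and $C_\bullet(S,T)$. For $\sigma$ in finitely many orbits, the finite chain $\phi(\sigma)$ lies within a bounded distance of $\sigma$. As $\B$ is locally finite, the formula
\[ \phi\Big(\sum_\sigma z''(\sigma)\sigma\Big)=\sum_\sigma z''(\sigma)\phi(\sigma) \]
involves only finitely many terms at each cell, for any equivariant $V$-valued chain $z''$ supported on finitely many orbits. The result is again equivariant and supported on finitely many orbits. This extension is compatible with sums and composites of maps.

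The differentials of $C_\bullet(S^*,T^*)$ and $C_\bullet(S,T)$ extend to $\partial$ followed by restriction to $T^*$ and to $T$, respectively. Since $T^*$ is open, $(\partial z')|_{T^*}=(\partial z)|_{T^*}=0$. Also $\iota z'=z|_T$. Set $w=h_jz'$, which is supported in $T\setminus S$. Lemma \ref{lem homotopy} gives $z|_T=(\partial w)|_T$, and the claim follows.

Now choose $\emptyset=S_0\subset S_1\subset\cdots$ in $\mathcal S$ exhausting the cells. Let $z_0\in\mathcal K_j(V)$ be a cycle. It vanishes on $S_0^*=\emptyset$. Given a cycle $z_n$ vanishing on $S_n^*$, apply the claim with $S=S_n$ and $T=S_{n+1}^*$. We get $w_n$ vanishing on $S_n$ such that the cycle $z_{n+1}=z_n-\partial w_n$ vanishes on $S_{n+1}^*$. At each cell, only finitely many $w_n$ and $z_n$ are non-zero. Hence $w=\sum_nw_n$ is an element of $\mathcal K_{j+1}(V)$, and $\partial w=z_0$. \qed

\subsection{Proof of Theorem \ref{thm main}}

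We first record where the spectral gap comes from.

\begin{lemma}\label{lem gap}
Let $G$ be almost simple with $d\geq2$. A unimodular closed subgroup $H$ of infinite covolume has a spectral gap.
\end{lemma}

\begin{proof}
The group $\widetilde G$ has Kazhdan's property (T) \cite[Theorem 1.6.1]{BHV08}. So it suffices to show that it fixes no non-zero $f\in L^2(H\bs G)$. The image $G^+$ of $\widetilde G$ is normal in $G$, and $G=G^+K_1$, where $K_1$ is the compact stabilizer of $C_0$. If $f\neq0$ is fixed by $G^+$, then $x\mapsto\int_{K_1}|f(xk)|^2\,dk$ is a non-zero $G$-invariant integrable function. This contradicts the infinite covolume.
\end{proof}

Let $H$ be as in Theorem \ref{thm main}. Conjugation by $h\in H$ scales the volume of a compact open subgroup by the modulus of $h$. So the bound on volumes forces $H$ to be unimodular. It also shows that every smooth $H$-module has bounded isotropy, and that an invariant set of cells has finite volume exactly when it has finitely many orbits. Finally, $H\bs G$ is compact exactly when there are finitely many $H$-orbits of cells.

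\medskip\noindent
\textbf{Case 1:} $H\bs G$ is not compact and $d\geq2$. Then $H\bs Y$ is infinite and its masses are bounded below. So $H$ has infinite covolume. By Lemma \ref{lem gap} and Theorem \ref{thm general}, $\Ext^1_H(\St_R,V)=0$ for all $V$. Hence $\St_R$ is projective.

\medskip\noindent
\textbf{Case 2:} $H\bs G$ is not compact and $d=1$. There may be no spectral gap, and we define $S^+$ directly. Call a connected component of $\B_S$ \emph{small} if its cells lie in finitely many $H$-orbits. Let $S^+$ consist of $S$ and the cells of all small components.

As the tree $\B$ is not small, $\emptyset^+=\emptyset$. If $S\neq\emptyset$, each component of $\B_S$ contains an endpoint of an edge in $S$. So the components fall into finitely many orbits, and $S^+\in\mathcal S$. If $S\subset T$, a small component of $\B_S$ is covered by $|T|$ and small components of $\B_T$. Thus \eqref{eqn plus} holds.

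A vertex of $\B_{S^+}$ lies in a component of $\B_S$ which is not small. It is therefore joined inside $\B_S$ to a vertex of $\B_T$. This is the vanishing of \eqref{eqn zero map} for $j=0$. Now Sections \ref{ss equivariant} and \ref{ss proof general} apply, and $\St_R$ is projective.

\medskip\noindent
\textbf{Case 3:} $H\bs G$ is compact. Normalize the Haar measure so that some compact open subgroup of $H$ has volume $1$. Since $R$ is good, the volume of each compact open subgroup defines a unit of $R$. Take $V=R$ with the trivial action, and consider the non-zero functional
\[ \lambda(z)=\sum_xz(x)\vol(H_x)^{-1}\qquad(z\in\mathcal K_0(R)), \]
where $x$ runs through the finitely many orbits of vertices. For $w\in\mathcal K_1(R)$, grouping the edges ending at $x$ into $H_x$-orbits gives
\[ \lambda(\partial w)=\sum_\tau w(\tau)\vol(H_\tau)^{-1}, \]
where $\tau$ runs through the orbits of oriented edges. The terms for $\tau$ and $-\tau$ cancel. If these lie in the same orbit, then $2w(\tau)=0$ and $2$ is invertible in $R$, so $w(\tau)=0$. Hence $\lambda\circ\partial=0$ and $H_0(\mathcal K_\bullet(R))\neq0$. By Lemma \ref{lem ext}, $\Ext^d_H(\St_R,R)\neq0$, and $\St_R$ is not projective. \qed

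\section{Applications}

\subsection{Reductive subgroups}

We prove Corollary \ref{cor algebraic}(1). Each compact subgroup of a connected reductive group $H$ fixes a point of its extended building. The volumes of the point stabilizers take finitely many values. So $H$ satisfies the hypothesis of Theorem \ref{thm main}. If $H\bs G$ were compact, it would have a finite invariant measure. Then $H$ would be Zariski dense by the Borel density theorem \cite[Chapter II, Section 4]{Ma91}, which is not the case. Theorem \ref{thm main} now applies. \qed

\begin{example}
Take $\GL_n(F)\subset\mathrm{PGL}_{n+1}(F)$, and let $\mathbb F_q$ be the residue field. Then $\St_R|_{\GL_n(F)}$ is projective whenever $q$ and $|\GL_n(\mathbb F_q)|$ are invertible in $R$. No condition is imposed on the order of $\GL_{n+1}(\mathbb F_q)$. For $R=\mathbb C$, this recovers the result of \cite{CS21} on the Steinberg representation.
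\end{example}

\subsection{Generalized Whittaker models}\label{ss whittaker}

Let $\mathrm{char}\,F=0$ and $R=\mathbb C$. Let $(e,h,f)$ be a non-zero $\mathfrak{sl}_2$-triple in $\mathfrak g=\mathrm{Lie}(G)$ such that the grading $\mathfrak g=\bigoplus\mathfrak g_k$ by $h$ is even. Let $P=LU$ be the parabolic subgroup with $\mathrm{Lie}(L)=\mathfrak g_0$ and $\mathfrak u=\mathrm{Lie}(U)=\bigoplus_{k>0}\mathfrak g_k$. Set
\[ \psi(\exp X)=\psi_F(\kappa(f,X))\qquad(X\in\mathfrak u), \]
where $\kappa$ is the Killing form and $\psi_F$ is a non-trivial character of $F$. For $l\in L$, set $\delta(l)=|\det(\Ad(l)|_{\mathfrak u})|$.

\begin{proof}[Proof of Corollary \ref{cor algebraic}(2)]
Set $H=H_0\ltimes U$. For $k>0$ and $X\in\mathfrak g_{-2}$, let $D_k(X)$ be the determinant of $(\mathrm{ad}\,X)^k:\mathfrak g_k\to\mathfrak g_{-k}$ in fixed bases. Then $D_k(f)\neq0$. As $\mathfrak g_{-k}$ is dual to $\mathfrak g_k$,
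\begin{equation}\label{eqn relative invariant}
\prod_{k>0}|D_k(\Ad(l)^{-1}f)|=\delta(l)^2\prod_{k>0}|D_k(f)|\qquad(l\in L).
\end{equation}
In particular $\delta=1$ on $H_0$, so $H$ is unimodular. The cocharacter attached to $h$ normalizes $H$ and scales its Haar measure non-trivially. Acting on the left, it scales the invariant measure of $H\bs G$ non-trivially, so that measure is infinite. By Lemma \ref{lem gap}, $H$ has a spectral gap.

Let $\tau$ be a smooth representation of $H_0$. We show that $V=\tau\otimes\psi$ has bounded isotropy. Suppose $V^{H_\sigma}\neq0$, so that $\psi$ is trivial on $U\cap H_\sigma$. By the Iwasawa decomposition, $y_\sigma=ul\cdot o$ with $u\in U$ and $l\in L$. Let $K_0$ be the pointwise stabilizer of the ball of radius $r_0$ about $o$. Then $ulK_0(ul)^{-1}$ fixes $\sigma$. Since $\psi$ is a character of $U$, it is trivial on $l(U\cap K_0)l^{-1}$. This confines $\Ad(l)^{-1}f$ to a compact subset of $\mathfrak g_{-2}$ which is independent of $\sigma$. By \eqref{eqn relative invariant}, $\delta(l)$ is bounded above.

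The volume of $H_{y_\sigma}$ is the product of the volume of its image in $H_0$ and of
\[ \vol(U\cap K_{y_\sigma})=\delta(l)\vol(U\cap K). \]
Both factors are bounded, the first because $H_0$ is reductive. Hence $\vol(H_\sigma)$ is bounded.

The functor $\pi\mapsto\pi_{U,\psi}$ is exact, and it is left adjoint to the exact functor $\tau\mapsto\tau\otimes\psi$. By Theorem \ref{thm general},
\[ \Ext^1_{H_0}((\St_{\mathbb C})_{U,\psi},\tau)\cong\Ext^1_H(\St_{\mathbb C},\tau\otimes\psi)=0 \]
for every $\tau$.
\end{proof}

\begin{example}\label{ex horospherical}
The hypotheses on volumes in Theorems \ref{thm main} and \ref{thm general} cannot be dropped. Let $G$ be almost simple with $d\geq2$, and let $U_0$ be the unipotent radical of $P_0$. Choose $a$ in a maximal split torus of $P_0$ which generates an infinite discrete group and preserves the Haar measure of $U_0$. Set $H=a^{\mathbb Z}\ltimes U_0$. As in the proof above, $H$ is unimodular, has infinite covolume and has a spectral gap. The Jacquet module $(\St_{\mathbb C})_{U_0}$ is a character $\chi$, and so
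\[ \Ext^1_H(\St_{\mathbb C},\chi)\cong\Ext^1_{\mathbb Z}(\chi,\chi)\cong\mathbb C . \]
\end{example}

\subsection{Lattices}

\begin{proof}[Proof of Corollary \ref{cor lattice}]
The group $\Gamma$ acts freely and cocompactly on the contractible complex $\B$. By \eqref{eqn resolution}, it is a duality group of dimension $d$ with dualizing module $\St_{\mathbb Z}$ (see \cite{BS76}). The subgroup $\Lambda$ is discrete, torsion-free and not cocompact. By Theorem \ref{thm main}, $\St_{\mathbb Z}$ is a projective $\mathbb Z[\Lambda]$-module. Duality and Shapiro's lemma give
\[ H^j(\Gamma,\mathbb Z[\Gamma]\otimes_{\mathbb Z[\Lambda]}N)\cong H_{d-j}(\Lambda,\St_{\mathbb Z}\otimes N)\cong\mathrm{Tor}^{\mathbb Z[\Lambda]}_{d-j}(\St_{\mathbb Z},N), \]
where the second isomorphism uses that $\St_{\mathbb Z}$ is free abelian. The last group vanishes for $j\neq d$.
\end{proof}

For example, let $d\geq3$, let $X$ be a $\Gamma$-set with no finite orbit, and let $A$ be an abelian group. The cohomology of $\Gamma$ commutes with direct sums, so $H^2(\Gamma,\bigoplus_XA)=0$. Thus every extension of $\Gamma$ by the permutation module $\bigoplus_XA$ splits, and is a wreath product.

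\end{document}
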